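\documentclass[11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}

\title{The Query Exponent of Testing Spectral Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many neighbor queries are needed to distinguish bounded-degree graphs with normalized second eigenvalue at most $\lambda$ from graphs far from having second eigenvalue at most $\lambda^\alpha$. We show that the optimal exponent of $n$, as a function of $\alpha\in(0,1)$, is
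\[
 \min\left\{1,\ \frac1{2-2\alpha}\right\}.
\]
The answer is the same whether expansion is required of the whole graph or of each component. The upper bound holds for every degree and every $\lambda$. It proves the soundness guarantee that Goldreich and Ron conjectured in 2000. For each $d\ge3$ we also determine the exponent of testing nearly Ramanujan graphs. It is below one exactly when the rejection threshold for the adjacency eigenvalue exceeds $(d-1)^{3/4}+(d-1)^{1/4}$. Finally, for $d\ge13$ and an interval of thresholds, testing edge expansion without a gap between acceptance and rejection requires $n^{1-o(1)}$ queries.

The tester compares two walk distributions by walking back from one of their endpoints. Its analysis repairs a graph with an arbitrarily small loss in the eigenvalue. The lower bounds rest on a sharp analysis of adaptive algorithms for noisy parities on a random regular graph.
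\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose a large regular graph is claimed to be nearly Ramanujan. The claim can be false even though the graph looks like a tree around almost every vertex and has no very sparse cut. Its only defect may be one eigenvalue that is too large. How much of the graph must be read to notice that eigenvalue? Goldreich and Ron~\cite{GR00} raised the problem of testing the second eigenvalue in 2000.

We work in the bounded-degree model~\cite{GR02}. The input is a simple graph $G$ on $[n]$ of maximum degree at most $d$, where $d\ge3$ is fixed. A query reads one of the $dn$ entries of its neighbor table. The graph is $\eps$-far from a class if at least $\eps dn$ entries must be changed to obtain a member of the class on the same vertex set.

Fix $D\ge d$, and let $P_G=I-L_G/D$, where $L_G$ is the Laplacian. For $D=d$ and regular $G$, this is the normalized adjacency matrix. For $D=2d$ it is the lazy walk. Let $\lambda(G)$ be the norm of $P_G$ on functions with sum zero, with $\lambda(G)=0$ for a single vertex. Put
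\[
 \cE_\lambda=\{G:\lambda(G)\le\lambda\},\qquad
 \cU_\lambda=\{G:\text{every component of $G$ lies in }\cE_\lambda\}.
\]
The edge expansion $h(G)$ is the minimum of $|\partial S|/|S|$ over nonempty sets of at most half the vertices, where $\partial S$ is the set of edges leaving $S$. We write $\Xi_c$ for the class of graphs all of whose components have edge expansion at least $c$.

Goldreich and Ron proposed to count collisions among the endpoints of random walks. They conjectured that $n^{1/2+\alpha}\operatorname{poly}(1/\eps)$ queries then suffice to accept $\cE_\lambda$ and reject graphs $\eps$-far from $\cE_{\lambda^{\Omega(\alpha)}}$. Czumaj and Sohler~\cite{CS10}, Kale and Seshadhri~\cite{KS11}, and Nachmias and Shapira~\cite{NS10} proved that a graph passing such a test is close to a combinatorial expander. Returning to eigenvalues through Cheeger's inequality squares the gap, and never certifies an eigenvalue near zero. Nachmias and Shapira obtain the conjecture for $\lambda$ in a restricted interval.

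Dinur and Goldreich~\cite{DG25} dropped the requirement of connectivity. Melissaris~\cite{Mel26} brought the query exponent for their problem arbitrarily close to $1/2$. All these algorithms are pseudo-testers: they reject only graphs that are far from a weaker level of expansion. The lower bounds of~\cite{CKKMP18,PS26,Mel26} show that the exponent must exceed $1/2$ by a small amount depending on that level. They leave open the exact exponent, and whether the gap between the two levels could be avoided with, say, $n^{0.9}$ queries.

\subsection{Our results}

For $0<\alpha<1$ and $0\le a\le1$, define
\[
 \kappa(\alpha)=\min\left\{1,\frac1{2-2\alpha}\right\},\qquad
 \Lambda_d(a)=\frac{(d-1)^{1-a/2}+(d-1)^{a/2}}d .
\]
The function $\Lambda_d$ decreases from $\Lambda_d(0)=1$ to the Ramanujan bound $\Lambda_d(1)=2\sqrt{d-1}/d$. Testers must answer correctly with probability at least $2/3$.

\begin{theorem}\label{thm:upper}
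Fix $0<\alpha<1/2$ and $\beta>0$, and fix thresholds of either of the following forms:
\begin{enumerate}[label=(\roman*)]
\item $0<\lambda<1$ and $\theta=\lambda^\alpha$, with any $D\ge d$;
\item $\lambda=\Lambda_d(a)$ and $\theta=\Lambda_d(\alpha a)$ for some $0<a\le1$, with $D=d$.
\end{enumerate}
For each $\cP\in\{\cE,\cU\}$ and every $0<\eps\le1$, there is a tester that accepts graphs in $\cP_\lambda$, rejects graphs $\eps$-far from $\cP_\theta$, and uses $O(\eps^{-3}n^{\kappa(\alpha)+\beta})$ queries. The implicit constant does not depend on $n$ or $\eps$.
\end{theorem}

Since $\kappa(\alpha)<1/2+\alpha$ for $\alpha<1/2$, part (i) gives the guarantee conjectured by Goldreich and Ron, with $\lambda^\alpha$ in place of $\lambda^{\Omega(\alpha)}$. Remark~\ref{rem:GR} shows that their own algorithm is also sound. With $D=2d$, Cheeger's inequalities turn part (i) into a pseudo-tester that accepts $\Xi_c$ and rejects graphs far from $\Xi_{\alpha c^2/(8d)}$. This recovers the tradeoff of~\cite{Mel26} with explicit constants. The next theorem shows that the exponent cannot be lowered.

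\begin{theorem}[Matching lower bound]\label{thm:lower}
Let $D=d\ge3$. Fix $0<\alpha<1$, $\lambda>\Lambda_d(1)$, and $\beta>0$. There is $\eps>0$ such that distinguishing $d$-regular graphs in $\cE_\lambda$ from $d$-regular graphs $\eps$-far from $\cU_{\Lambda_d(\alpha)}$ requires $n^{\kappa(\alpha)-\beta}$ queries, for all sufficiently large $n$ divisible by four.
\end{theorem}

To compare the theorems, take $D=d$. Let $e_d(\lambda,\theta)$ be the infimum of the numbers $e$ such that, for every fixed $\eps$, there is an $O(n^e)$-query tester with thresholds $\lambda,\theta$. For both $\cE$ and $\cU$, and every $0<\alpha<1$, we obtain
\begin{equation}\label{eq:exact}
 \lim_{\lambda\downarrow\Lambda_d(1)}e_d(\lambda,\Lambda_d(\alpha))=\kappa(\alpha)
 \quad(d\ge3),\qquad
 \sup_{d,\lambda}e_d(\lambda,\lambda^\alpha)=\kappa(\alpha).
\end{equation}
For the lower bound in the second identity, fix $\alpha'<\alpha$. When $d$ is large and $\lambda$ is just above $\Lambda_d(1)$, we have $\lambda^\alpha<\Lambda_d(\alpha')$, so Theorem~\ref{thm:lower} applies with $\alpha'$. The first identity locates a threshold at $\alpha=1/2$, which corresponds to the adjacency eigenvalue $(d-1)^{3/4}+(d-1)^{1/4}$.

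The same instances show that pseudo-testers for edge expansion cannot be replaced by testers with a single threshold.

\begin{theorem}[A gap is necessary]\label{thm:edge}
Fix $d\ge13$ and constants $c,c'$ with
\[
 \frac d2\left(1-(d-1)^{-1/4}\right)<c'\le c<\frac d2-\sqrt{d-1}.
\]
There is $\eps>0$ such that distinguishing $d$-regular graphs with $h(G)\ge c$ from $d$-regular graphs $\eps$-far from $\Xi_{c'}$ requires $n^{1-o(1)}$ queries, for $n$ divisible by four.
\end{theorem}

The interval is nonempty for every $d\ge13$, and the statement covers expansion with and without connectivity. To our knowledge, these are the first nearly linear lower bounds for testing expansion at constant distance.

\subsection{Further related work}

Estimating a transition probability by walks from both ends goes back to~\cite{GR00,KPS13}; see also~\cite{BL15}. Melissaris~\cite{Mel26} starts new walks at collision locations. We add a known collision to the samples, a device related to auxiliary-variable methods in Monte Carlo inference~\cite{AR09,CM17}. Dividing the work among accuracy levels is Levin's investment strategy, described in~\cite{Gol17}.

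Pruning lemmas for edge expansion, such as those in~\cite{SW19,Mel26}, lose a constant factor. Alon~\cite{Alon21} changes the number of vertices of a nearly Ramanujan graph with a small loss in the eigenvalue, using neighborhoods that are trees. Our repair lemmas assume nothing about neighborhoods. They use the IMS localization formula from the theory of Schr\"odinger operators~\cite{Sim83}.

Our hard distributions are the noisy-parity lifts of Chiplunkar, Kapralov, Khanna, Mousavifar, and Peres~\cite{CKKMP18}, also used in~\cite{PS26,Mel26}. What is new is the range of query budgets for which we prove them indistinguishable. Cycle expansions of likelihood ratios and non-backtracking approximate eigenvectors are standard for block models~\cite{MNS15,BLM18}. Our treatment of adaptivity loses a logarithmic factor per degree, as in Tal's Fourier bounds for decision trees~\cite{Tal20}.

\section{Techniques and proof overview}\label{sec:overview}

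\subsection{Comparing two walk distributions}

In a component with second eigenvalue at most $\lambda$, any two $t$-step walk distributions are at distance $O(\delta)$, where $\delta=\sqrt n\lambda^t$. An eigenvalue $\lambda^\alpha$ leaves a trace of size $\lambda^{\alpha t}$. This trace exceeds $\delta$ once $\lambda^{-t}>n^{1/(2-2\alpha)}$. We must therefore compare two walk distributions to accuracy $\delta$ using about $\lambda^{-t}=\sqrt n/\delta$ walks. A test that saw only their endpoints would need order $\sqrt n/\delta^2$ samples.

We draw an endpoint $y$ and estimate its probability from each start by counting collisions at time $t/2$ between forward walks and walks from $y$. On an arbitrary graph these counts can be badly concentrated. We avoid this difficulty by counting the midpoint of the walk that produced $y$ as one of the samples from $y$. The ratio of the two counts is then an exact likelihood ratio, and soundness follows from convexity.

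\subsection{Repairing the graph without losing the eigenvalue}

If most edges pass the comparison, the graph splits, with few edges cut, into parts on which the walk distributions nearly agree. The walk contracts every function of sum zero supported on such a part. It remains to detach the part without creating a new large eigenvalue.

Any new eigenvector would live near the modified edges. We exclude it with a positive function $h$ satisfying $Ph\le zh$ there, where $z$ is slightly above the old eigenvalue. Deleting an edge $vw$ replaces the term $h(w)$ in $(Ph)(v)$ by $h(v)$, so the inequality survives the deletion of a set $\{h\ge1\}$. For the connected problem, a similar argument lets us put the deleted vertices back.

\subsection{Why the same exponent appears in the lower bound}

Put $r=d-1$. We hide an eigenvalue $\Lambda_d(\alpha)$ in a $2$-lift by giving each edge sign a bias $\rho=r^{-\alpha/2}$ toward a hidden parity. Only cycles carry information, and a cycle of length $\ell$ carries about $\rho^{2\ell}$. A breadth-first search with $Q$ queries closes about $Q^2/n$ cycles of length $2\log_rQ$. Their total information is $Q^{2-2\alpha}/n$.

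We show that no strategy does much better. A martingale inequality bounds the likelihood ratio by a weighted count of cycles, even when the exploration depends on the signs. To count paths, we orient each one so that at most half of its steps move away from the roots of the search forest. The steps toward the roots involve no choices.

\section{Preliminaries}\label{sec:prelim}

We keep the notation $r=d-1$ and abbreviate $P_G$ to $P$. Unmarked norms are Euclidean or operator norms, logarithms are natural, and $x_+=\max\{x,0\}$. Implicit constants may depend on all fixed parameters, but not on $n$ or $\eps$. We write $M[U]$ for the principal submatrix of $M$ on $U$. The Schur test says that a symmetric nonnegative matrix $M$ has norm at most $z$ if $Mh\le zh$ for some strictly positive vector $h$.

To treat both parts of Theorem~\ref{thm:upper} together, put $u=\lambda$ and $\theta(\gamma)=\lambda^\gamma$ in case (i). Put $u=r^{-a/2}$ and $\theta(\gamma)=\Lambda_d(\gamma a)$ in case (ii). In both cases $\theta(\cdot)$ is strictly decreasing on $[0,1]$, and the two thresholds are $\theta(1)$ and $\theta(\alpha)$.

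\begin{lemma}[Walk polynomials]\label{lem:poly}
For every $s\ge1$ there is a polynomial $p_s$ such that $K=p_s(P)$ is symmetric and stochastic, each row of $K$ can be sampled with $O(s)$ queries, and for $0<\gamma\le1$,
\[
 |p_s(x)|\le4su^s\quad(|x|\le\lambda),\qquad
 |p_s(x)|\ge u^{\gamma s}\quad(\theta(\gamma)\le|x|\le1).
\]
\end{lemma}

\begin{proof}
In case (i), take $p_s(x)=x^s$. In case (ii), use the non-backtracking walk~\cite{ABLS07}. An empty position in a neighbor list counts as a loop that leaves and returns through that position. The first step uses a uniform position. Each later step uses a uniform position other than the one of arrival. Counting extensions of walks gives $p_0=1$, $p_1=x$, and $rp_{s+1}=dxp_s-p_{s-1}$.

Let $z_1,z_2$ be the roots of $rz^2-dxz+1$, with $|z_1|\ge|z_2|$. Then
\[
 p_s(x)=z_1^s+(x-z_1)\sum_{i=0}^{s-1}z_1^iz_2^{s-1-i}.
\]
We have $|z_1|=r^{-1/2}$ if $|x|\le\Lambda_d(1)$, and $|z_1|=r^{-b/2}$ if $|x|=\Lambda_d(b)$. The upper bound follows from $|x|\le2|z_1|$. For $x=\Lambda_d(b)$, both roots are positive and $x-z_1=(z_1^{-1}-z_1)/d\ge0$, so $p_s(x)\ge z_1^s$. Finally, $p_s(-x)=(-1)^sp_s(x)$.
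\end{proof}

\begin{lemma}\label{lem:rows}
Suppose $\|K^2(x,\cdot)-K^2(x',\cdot)\|_1\le\delta$ for all $x,x'$ in a set $B$. Then $\|Kf\|^2\le2\delta\|f\|^2$ for every $f$ of sum zero supported on $B$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto these functions. For such an $f$, subtracting one fixed row of $K^2$ from the rows indexed by $B$ shows that $\|K^2f\|_1\le\delta\|f\|_1$. The projection $\Pi$ at most doubles the $\ell_1$ norm. Hence every eigenvalue of the symmetric matrix $\Pi K^2\Pi$ is at most $2\delta$.
\end{proof}

\section{The tester}\label{sec:tester}

Let $K$ be any symmetric stochastic matrix on $[n]$, and fix vertices $x,x'$. The \emph{experiment of size $q$} is as follows.
\begin{enumerate}
\item Draw $X_1,\dots,X_q$ from $K(x,\cdot)$ and $X'_1,\dots,X'_q$ from $K(x',\cdot)$, independently.
\item Let $Y_1$ be a uniformly chosen one of these $2q$ samples. Draw $y$ from $K(Y_1,\cdot)$, and then draw $Y_2,\dots,Y_q$ independently from $K(y,\cdot)$.
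\item Let $M$ count the pairs $(i,j)$ with $X_i=Y_j$, and let $M'$ count those with $X'_i=Y_j$. Output $S_q=|M-M'|/(M+M')$.
\end{enumerate}
Step 2 ensures that $M+M'\ge1$. For $\Delta\ge0$, put $\Phi(q,\Delta)=\E(S_q-\Delta)_+$. Let $\E_y$ refer to the simpler experiment in which $y$ is fixed and all of $Y_1,\dots,Y_q$ are drawn from $K(y,\cdot)$, independently of everything else.

\begin{lemma}[Convexity]\label{lem:convex}
We have
\begin{equation}\label{eq:phi}
 \Phi(q,\Delta)=\frac1{2q^2}\sum_y\E_y\bigl(|M-M'|-\Delta(M+M')\bigr)_+ .
\end{equation}
Consequently $\Phi(2q,\Delta)\le\Phi(q,\Delta)$ and $\TV(K^2(x,\cdot),K^2(x',\cdot))\le\Phi(q,0)$.
\end{lemma}

\begin{proof}
If step 2 selects a sample with value $v$, it produces $y$ with probability $K(v,y)=K(y,v)$. This equals the probability of $Y_1=v$ under $\E_y$. Thus, for any function $g$ of $(M,M')$,
\[
 \E g=\sum_y\E_y\Bigl[\frac g{2q}\sum_i\bigl(\one_{X_i=Y_1}+\one_{X'_i=Y_1}\bigr)\Bigr]
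     =\sum_y\E_y\Bigl[g\,\frac{M+M'}{2q^2}\Bigr],
\]
where the second equality uses symmetry among the $Y_j$. This proves Eq.~\eqref{eq:phi}.

The function $(w,w')\mapsto(|w-w'|-\Delta(w+w'))_+$ is convex and positively homogeneous. Under $\E_y$, the pair $(M,M')/q^2$ has mean $(K^2(x,y),K^2(x',y))$. By halving the lists, the corresponding pair at size $2q$ is an average of four pairs distributed as at size $q$. Jensen's inequality gives both consequences.
\end{proof}

\begin{lemma}[The experiment on an expander]\label{lem:complete}
Let $q\le Q\le n$. Suppose $x,x'$ lie in a set $C$ that $K$ never leaves, and $K$ has norm at most $Q^{-1/2}$ on functions of sum zero on $C$. If $n\ge2$ and $32\sqrt{n\log n}/q\le\Delta\le1$, then
\[
 \Phi(q,\Delta)=O\!\left(\frac{n\log n}{qQ\Delta}\right),
\]
with an absolute implicit constant.
\end{lemma}

\begin{proof}
Put $m=|C|$, $A=mM/q^2$, and $A'=mM'/q^2$. In this proof $y$ is uniform in $C$ and the samples follow $\E_y$. By Eq.~\eqref{eq:phi}, $\Phi(q,\Delta)=\frac12\E(|A-A'|-\Delta(A+A'))_+$. Since $|A-1|-\Delta A\le2|A-1|-\Delta$, and likewise for $A'$, it suffices to bound $\E(|A-1|-\Delta/2)_+$.

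Use a bar for expectation conditional on $y,Y_1,\dots,Y_q$. Then $\bar A-1=q^{-1}\sum_jg(Y_j)$, where $g=mK(x,\cdot)-1$. Under the uniform distribution on $C$, the function $g$ has mean zero and mean square at most $m/Q$. Hence $Kg$ has mean square at most $m/Q^2$, and
\[
 \E(\bar A-1)^2\le\frac m{qQ}+\frac m{Q^2}\le\frac{2n}{qQ}.
\]

Next write $A=\sum_iZ_i$, where $Z_i=mq^{-2}|\{j:Y_j=X_i\}|$. Then $\sum_iZ_i^2=mq^{-2}A+T$, where $T$ is $m^2q^{-4}$ times the number of triples $(i,j,j')$ with $j\ne j'$ and $X_i=Y_j=Y_{j'}$. We have
\[
 \E T\le\frac mq\sum_vK(x,v)\sum_yK(y,v)^2
      \le\frac mq\left(\frac1m+\frac1Q\right)\le\frac{2n}{qQ}.
\]

The $Z_i$ are conditionally independent. For an independent copy $Z'$ of a bounded random variable $Z$, symmetry gives $\E\exp(\tau(Z-Z')-\tau^2(Z-Z')^2/2)\le1$ for all real $\tau$, as in~\cite{dlP99}. Use $(Z-Z')^2/2\le Z^2+Z'^2$ and apply Jensen's inequality to $Z'$. Multiplying over $i$ yields
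\[
 \E\exp\Bigl(\tau(A-\bar A)-\tau^2\bigl(mq^{-2}(A+\bar A)+T+\bar T\bigr)\Bigr)\le1.
\]
Apply this with $\pm\tau$, where $\tau=64\log n/\Delta$. The assumption on $\Delta$ gives $\tau m/q^2\le\Delta/16$. By Markov's inequality, except with probability $2n^{-4}$,
\[
 |A-\bar A|\le\tfrac{\Delta}{16}(A+\bar A+1)+\tau(T+\bar T).
\]
Rearranging gives $|A-1|\le\Delta/5+2|\bar A-1|+2\tau(T+\bar T)$. Since $2w\le\Delta/4+4w^2/\Delta$ for every $w$,
\[
 (|A-1|-\Delta/2)_+\le4(\bar A-1)^2/\Delta+2\tau(T+\bar T).
\]
The expectation of the right side has the claimed order. The exceptional event contributes at most $2n^{-3}$, because $0\le A\le n$.
\end{proof}

Let $Q\le n$ be a power of two, and let $C_1$ be a large absolute constant. Put
\[
 \Delta_0=\frac{C_1\sqrt n\log n}Q,\qquad \Delta_j=2^j\Delta_0,\qquad q_j=2^{-j}Q.
\]
For every $j\ge0$ with $\Delta_j<1$, the \emph{pair test} runs $2^j$ independent experiments of size $q_j$. It rejects if any experiment at level $j$ outputs more than $\Delta_j$. Every $q_j$ used is an even integer.

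\begin{proposition}[Pair test]\label{prop:pair}
The pair test draws $O(Q\log n)$ samples from rows of $K$. If $\TV(K^2(x,\cdot),K^2(x',\cdot))\ge4\Delta_0$, it rejects with probability at least $9/10$. If $x,x'$ lie in a set $C$ as in Lemma~\ref{lem:complete}, it accepts with probability at least $9/10$.
\end{proposition}

\begin{proof}
Each of the $O(\log n)$ levels draws at most $3Q$ samples. Put $\pi_j=\Pr[S_{q_j}>\Delta_j]$. Lemma~\ref{lem:convex} gives
\[
 \Phi(q_j,\Delta_j)\le\Delta_j\pi_j+\Phi(q_j,\Delta_{j+1})
                  \le\Delta_j\pi_j+\Phi(q_{j+1},\Delta_{j+1}).
\]
Since $\Phi(q,\Delta)=0$ for $\Delta\ge1$, the total variation distance is at most
\[
 \Delta_0+\Phi(q_0,\Delta_0)\le\Delta_0\Bigl(1+\sum_j2^j\pi_j\Bigr).
\]
If that distance is at least $4\Delta_0$, the test accepts with probability at most $\exp(-\sum_j2^j\pi_j)\le e^{-3}$.

For the last claim, Lemma~\ref{lem:complete} gives $\pi_j\le2\Phi(q_j,\Delta_j/2)/\Delta_j=O(2^{-j}/(C_1^2\log n))$. Hence $\sum_j2^j\pi_j\le1/10$ for large $C_1$.
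\end{proof}

\section{From contracting sets to expanders}\label{sec:repair}

Call a nonempty vertex set $B$ \emph{$\theta$-contracting} if $|\langle f,Pf\rangle|\le\theta\|f\|^2$ for every $f$ of sum zero supported on $B$. In this section, $\theta\ge0$ and $\xi>0$ are arbitrary constants with $\theta+\xi<1$. Put $z=\theta+\xi/2$, and fix a positive integer $R$ with $2/R^2\le\xi/4$. Given $B$, call a set $U$ \emph{small} if $2\sqrt{|U|/|B|}\le\xi/4$.

Let $B$ be $\theta$-contracting and let $g$ be supported on $B$. Splitting off the part of $g$ that is constant on $B$ gives
\begin{equation}\label{eq:mean}
 |\langle g,Pg\rangle|\le\theta\|g\|^2+2\|g\|\,\Bigl|\sum_vg(v)\Bigr|\big/\sqrt{|B|}.
\end{equation}
In particular, $\|P[U]\|\le z-\xi/4$ for small $U\subseteq B$. The matrix
\[
 \Gamma_U=(zI-P[U])^{-1}=\sum_{k\ge0}z^{-k-1}P[U]^k
\]
therefore has norm at most $4/\xi$. Its entries are nonnegative and increase with $U$.

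\begin{lemma}[Localization]\label{lem:local}
Let $B$ be $\theta$-contracting in $G$. Let $G'$ have maximum degree at most $d$, and let $X\subseteq V(G')$. Suppose $V(G')\setminus X\subseteq B$, and $P_{G'}$ and $P_G$ have the same principal submatrix on this set. Let $U$ be the set of vertices at distance less than $R$ from $X$ in $G'$. If $U$ is small and $\|P_{G'}[U]\|\le z$, then $\lambda(G')\le\theta+\xi$.
\end{lemma}

\begin{proof}
Write $P'=P_{G'}$, and let $f$ be a unit vector of sum zero on $V(G')$. Put $\phi(v)=\frac\pi2\min\{1,\operatorname{dist}(v,X)/R\}$, $f_1=f\cos\phi$, and $f_2=f\sin\phi$. Then
\[
 \langle f,P'f\rangle-\langle f_1,P'f_1\rangle-\langle f_2,P'f_2\rangle
 =\sum_{v,w}P'(v,w)f(v)f(w)\bigl(1-\cos(\phi(v)-\phi(w))\bigr).
\]
The right side has absolute value at most $\pi^2/(8R^2)\le\xi/4$. The function $f_1$ is supported on $U$, so $|\langle f_1,P'f_1\rangle|\le z\|f_1\|^2$. The function $f_2$ vanishes on $X$, and $|\sum f_2|=|\sum(f-f_2)|\le\sqrt{|U|}$. By Eq.~\eqref{eq:mean}, $|\langle f_2,P'f_2\rangle|\le\theta\|f_2\|^2+\xi/4$. Adding these bounds gives $|\langle f,P'f\rangle|\le z+\xi/2$.
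\end{proof}

\subsection{Pruning to an induced expander}

\begin{lemma}[Spectral pruning]\label{lem:prune}
There is $C=C(d,\xi)$ such that every $\theta$-contracting set $B$ with $C|\partial B|<|B|$ contains a nonempty set $W$ satisfying
\[
 |B\setminus W|\le C|\partial B|,\qquad\lambda(G[W])\le\theta+\xi.
\]
\end{lemma}

\begin{proof}
For $v\in B$, let $b(v)$ be the probability that one step from $v$ leaves $B$, and let $S$ be the support of $b$. Both $|S|$ and $\|b\|^2$ are at most $|\partial B|$. For small $U\subseteq B$, put $h_U=\Gamma_U(b|_U)$, extended by zero, and $T_U=\{v:h_U(v)\ge1\}$. Then $T_U$ increases with $U$, and
\[
 |T_U|\le\|h_U\|^2\le16\xi^{-2}|\partial B|.
\]

Start with $U_0=\emptyset$. Let $U_{i+1}$ consist of the vertices within distance $R$ of $S\cup T_{U_i}$ in $G[B]$. It has at most $d^{R+1}(1+16\xi^{-2})|\partial B|$ vertices, so it is small if $C$ is large enough. The sets $U_i$ increase, and hence stabilize at a set $U$. Put $h=h_U$, $T=T_U$, and $W=B\setminus T$.

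On $U$ we have $zh=Ph+b$. The function $h$ is positive on $S\cup T$, and every vertex of $U$ is joined to this set by a path in $U$. Thus $h$ is positive on $U$.

Let $P'=P_{G[W]}$. It is obtained from $P[W]$ by adding the probability of leaving $W$ to the diagonal. For $v\in U\cap W$ we have $h(v)<1$, while $h\ge1$ on $T$. Therefore
\begin{align*}
 \sum_{w\in W}P'(v,w)h(w)
 &=\sum_{w\in W}P(v,w)h(w)+\Bigl(\sum_{w\in T}P(v,w)+b(v)\Bigr)h(v)\\
 &\le(Ph)(v)+b(v)=zh(v).
\end{align*}
The Schur test gives $\|P'[U\cap W]\|\le z$.

Let $X$ consist of the vertices of $W$ with a neighbor outside $W$. Each is within distance one of $S\cup T$ in $G[B]$. Hence all vertices at distance less than $R$ from $X$ in $G[W]$ lie in $U\cap W$, and Lemma~\ref{lem:local} applies.
\end{proof}

\subsection{Restoring the deleted vertices}

\begin{lemma}[Spectral insertion]\label{lem:insert}
There is $\tau>0$, depending only on $d,\theta,\xi$, with the following property. If $H$ has $m$ vertices, $\lambda(H)\le\theta$, and $k\le\tau m$, then we can add $k$ vertices, delete $dk$ edges, and add $dk$ edges to obtain a simple graph $H'$ of maximum degree at most $d$ with $\lambda(H')\le\theta+\xi$.
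\end{lemma}

\begin{proof}
Take $B=V(H)$. Put $\vartheta=1-(1-z)D/d\le z$, and choose an integer $t$ with $4z^t/\xi<1$. For small $\tau$, we can greedily choose $dk$ disjoint balls of radius $t+R$ with no edges between them. We may also assume that their union, together with the $k$ new vertices, is small.

Fix one ball $U$ and write $\Gamma=\Gamma_U$. Its entries are positive, and its diagonal entries lie in $[1,4/\xi]$. If $v$ and all its neighbors lie in $U$, then the $(v,v)$ entry of $(zI-P[U])\Gamma=I$ gives
\[
 \frac1D\sum_{w\sim v}\bigl(\Gamma(v,v)-\Gamma(w,v)\bigr)>(1-z)\Gamma(v,v).
\]
So some neighbor $w$ satisfies $\Gamma(w,v)\le\vartheta\Gamma(v,v)$. Starting at the center, move from $v$ to this neighbor whenever $\Gamma(w,w)<\Gamma(w,v)$. Each move multiplies the diagonal entry by at most $z$, so there are fewer than $t$ moves. We stop at an edge $vw$ within distance $t$ of the center such that
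\[
 \Gamma(w,v)\le\vartheta\Gamma(v,v),\qquad\Gamma(w,v)\le\Gamma(w,w).
\]
Put $h_v=\Gamma(\cdot,v)/\Gamma(v,v)$, $h_w=\Gamma(\cdot,w)/\Gamma(w,w)$, and $h=\min\{h_v,h_w\}$. Each of these functions $g$ satisfies $P[U]g\le zg$. Moreover, $h(w)=h_v(w)\le\vartheta$ and $h(v)=h_w(v)\le1$.

In each ball, delete $vw$ and join $w$ to a new vertex, using each new vertex for $d$ balls. Set $h=1$ at the new vertices, and $h=0$ at old vertices outside the balls. We claim that $P_{H'}h\le zh$ on the support of $h$. Only three kinds of rows have changed.
\begin{itemize}
\item At $w$, compare with the inequality for $h_v$. The term $h_v(v)/D=1/D$ is replaced by the equal contribution of the new neighbor.
\item At $v$, compare with the inequality for $h_w$. The term $h_w(w)/D=1/D$ is replaced by $h(v)/D\le1/D$.
\item At a new vertex, $P_{H'}h$ is at most $1-d/D+d\vartheta/D=z$.
\end{itemize}
Let $X$ consist of the new vertices and the ends of the deleted edges. The Schur test and Lemma~\ref{lem:local} finish the proof.
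\end{proof}

\section{Completeness, soundness, and query complexity}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Choose $\alpha<\alpha_1<1/2$ with $\kappa(\alpha_1)<\kappa(\alpha)+\beta$. Put $\theta_1=\theta(\alpha_1)$ and $\xi=(\theta-\theta_1)/3$. Let $\eta=\eta_0\eps$ for a sufficiently small constant $\eta_0>0$. Let $s$ be the least positive integer with
\[
 u^{-2s(1-\alpha_1)}\ge\eps^{-1}\sqrt n\log^5n.
\]
Put $K=p_s(P)$, and let $Q$ be the largest power of two not exceeding $(4su^s)^{-2}$. If $n$ is below a fixed constant, or $\eps<1/n$, or $Q>n$, we read the whole graph. Otherwise $s=O(\log n)$, and
\begin{equation}\label{eq:delta}
 \Delta_0=O\bigl(\eps u^{2\alpha_1s}/\log^2n\bigr).
\end{equation}

The tester samples $\lceil10d/\eta\rceil$ pairs. For $\cU$, it samples a uniform entry of the neighbor table and uses the corresponding edge, if there is one. For $\cE$, it pairs vertex $1$ with a uniform vertex. On each pair it takes the majority of $O(\log(1/\eta))$ runs of the pair test, and it rejects if some majority rejects. For $\eps\ge1/n$ we have $Q=O((\eps^{-1}\sqrt n\log^5n)^{1/(1-\alpha_1)})$, so the query bound holds in all cases.

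If $G\in\cP_\lambda$, every sampled pair lies in a component on which $K$ has norm at most $Q^{-1/2}$ on functions of sum zero. Proposition~\ref{prop:pair} and a union bound give completeness.

For soundness, call a pair \emph{good} if its two rows of $K^2$ are at total variation distance less than $4\Delta_0$. If more than $\eta n$ of the pairs that can be sampled are not good, the tester rejects with probability at least $2/3$. Assume there are at most $\eta n$ such pairs. We show that $G$ is not $\eps$-far from $\cP_\theta$.

Let $B$ be any nonempty set in which every two vertices are joined by a chain of $O(\eta^{-1}\log n)$ good pairs. By Lemma~\ref{lem:rows} and Eq.~\eqref{eq:delta}, a unit vector $f$ of sum zero supported on $B$ satisfies $\|Kf\|^2=O(u^{2\alpha_1s}/\log n)$. By Lemma~\ref{lem:poly}, its projection onto the eigenspaces of $P$ with eigenvalues of absolute value at least $\theta_1$ has squared norm $O(1/\log n)\le\xi$. Thus $B$ is $(\theta_1+\xi)$-contracting.

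For $\cE$, let $B$ consist of the vertices forming a good pair with vertex $1$. Then $|B|\ge(1-\eta)n$ and $|\partial B|\le d\eta n$. Lemma~\ref{lem:prune} gives an induced subgraph in $\cE_{\theta_1+2\xi}$ that omits $O(\eta n)$ vertices. Lemma~\ref{lem:insert} restores those vertices and gives a graph in $\cE_\theta$.

For $\cU$, partition the vertices by growing balls in the graph of good edges. Among the vertices not yet assigned, grow a ball until the next layer would add at most an $\eta$ fraction of its size, and make this ball a part. Every part has radius $O(\eta^{-1}\log n)$, so it is $(\theta_1+\xi)$-contracting. At most $(d+1)\eta n$ edges of $G$ join different parts. Apply Lemma~\ref{lem:prune} to each part $B$ with $C|\partial B|<|B|$, and keep only the edges inside the resulting sets. All other vertices become singletons, and there are at most $C\sum_B|\partial B|=O(\eta n)$ of them. The resulting graph lies in $\cU_\theta$.

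In both cases we have changed $O(\eta n)$ entries, which is fewer than $\eps dn$ for small $\eta_0$.
\end{proof}

\begin{remark}[The Goldreich--Ron tester]\label{rem:GR}
For a fixed $\beta>0$ and $t=\Theta(\log n/\log(1/\lambda))$, the collision tester of~\cite{GR00} rejects unless $\|P^t(x,\cdot)-\one/n\|^2\le n^{-1-\beta}$ on a set $B$ containing all but a small multiple of $\eps n$ vertices. For $f$ of sum zero supported on $B$, this gives $\|P^tf\|\le n^{-\beta/2}\|f\|$. By Jensen's inequality, $B$ is $n^{-\beta/(2t)}$-contracting. Lemmas~\ref{lem:prune} and~\ref{lem:insert} then show that $G$ is $\eps$-close to $\cE_{\lambda^{\Omega(\beta)}}$. Goldreich and Ron derived this conclusion from an auxiliary combinatorial conjecture. Our argument bypasses that auxiliary statement and does not prove it.
\end{remark}

\section{A matching lower bound}\label{sec:lower}

Let $N=n/2$ be even, and let $G_0$ be a uniformly random simple $d$-regular graph on $[N]$. Signs $Y_e\in\{\pm1\}$ on its edges define a lift $G$ on $[N]\times\{\pm1\}$, in which $(v,s)$ is adjacent to $(w,sY_{vw})$. In the \emph{uniform} distribution, the signs are independent and unbiased. In the \emph{planted} distribution with bias $\rho$, we set $Y_{vw}=\sigma_v\sigma_wZ_{vw}$. Here all signs $\sigma_v,Z_e$ are independent, $\E\sigma_v=0$, and $\E Z_e=\rho$.

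A \emph{base query} names a half-edge of $G_0$, and returns the half-edge matched to it and the sign of their edge. One base query simulates one neighbor query to $G$.

\begin{proposition}[Noisy parities]\label{prop:parity}
Fix $0<\alpha<1$ and $\gamma<\kappa(\alpha)$, and put $\rho=r^{-\alpha/2}$. For every algorithm making at most $N^\gamma$ base queries, the transcript distributions under uniform and planted signs are at total variation distance $o(1)$, uniformly over the algorithm.
\end{proposition}

We may assume that $\gamma>1/2$ and that the algorithm is deterministic. We may also assume that it makes exactly $Q=\lfloor N^\gamma\rfloor$ queries, each revealing a new edge. Let $H$ be the revealed graph. The likelihood ratio of its signs is
\[
 \cL=\E_\sigma\prod_{vw\in H}(1+\rho Y_{vw}\sigma_v\sigma_w)
    =\sum_{F\subseteq H\text{ even}}\rho^{|F|}\prod_{e\in F}Y_e,
\]
where an edge set is \emph{even} if all its degrees are even. The transcript distance is $\E(1-\cL)_+$ under uniform signs. It suffices to prove that $\cL\to1$ in probability under uniform signs.

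We may generate $G_0$ by a uniform matching of half-edges, because the resulting multigraph is simple with probability bounded away from zero. Each query then returns any particular unmatched half-edge with conditional probability at most $1/N$.

The queries define a rooted forest on at most $2Q$ vertices. A vertex queried before it has been seen becomes a root. If a query returns an unseen vertex, that vertex becomes a child of the queried vertex. Every other revealed edge is a \emph{closing} edge. Put $k_0=\lceil\log N\rceil$. Call an edge \emph{special} if it is closing, or if it is a forest edge whose child has depth divisible by $k_0$. For $F\subseteq H$, let $s(F)$ count its special edges, and put
\[
 w(F)=\rho^{2|F|}\omega^{s(F)},\qquad\omega=C_2\log^2N,
\]
where $C_2$ is a large constant.

\subsection{Removing the dependence on adaptively chosen signs}

Consider a process with $T$ steps. At step $t$, an index $i_t$ is chosen from a finite set $I$, possibly at random and depending on the past. Then a fresh unbiased sign $\chi_t$ is drawn. For a fixed function $c:I^j\to\mathbb R$, put
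\[
 Z_t(c)=\sum_{t_1<\dots<t_j\le t}c(i_{t_1},\dots,i_{t_j})\chi_{t_1}\cdots\chi_{t_j},\qquad
 V_t(c)=\sum_{t_1<\dots<t_j\le t}c(i_{t_1},\dots,i_{t_j})^2.
\]

\begin{lemma}[Moments under adaptive sampling]\label{lem:moments}
Let $M\ge\max\{T,|I|,8\}$ and $p=\log M$. If every nonzero value of $|c|$ lies in $[2^{-M},1]$, then
\[
 \Bigl\|\max_{t\le T}|Z_t(c)|/\sqrt{V_t(c)}\Bigr\|_{L^p}\le(Cp)^j,
\]
where $C$ is absolute and $0/0=0$.
\end{lemma}

\begin{proof}
The case $j=0$ is immediate. For $j\ge1$, put $c^i=c(\cdot,i)$. The increments of $Z_t(c)$ and $V_t(c)$ are $\chi_tZ_{t-1}(c^{i_t})$ and $V_{t-1}(c^{i_t})$, respectively. In particular, $V_t(c)$ is nondecreasing and is known before $\chi_t$ is drawn. Let $W$ be the maximum of $|Z_t(c^i)|/\sqrt{V_t(c^i)}$ over all $i,t$. By induction,
\[
 \|W\|_{L^p}\le|I|^{1/p}(Cp)^{j-1}\le e(Cp)^{j-1}.
\]

For an integer $k$, stop the martingale $Z_t(c)$ just before $V_t(c)$ first exceeds $2^k$. The sum of its squared increments is at most $2^kW^2$. By the inequalities of Burkholder and Doob~\cite{Bur73}, its maximum absolute value has $L^p$ norm $O(p2^{k/2}\|W\|_{L^p})$. It agrees with $Z_t(c)$ whenever $2^{k-1}<V_t(c)\le2^k$. Nonzero values of $V_t(c)$ lie in $[2^{-2M},2^M]$, so only $3M+1$ values of $k$ are needed. Taking the maximum over them costs a factor $(3M+1)^{1/p}=O(1)$.
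\end{proof}

\begin{lemma}\label{lem:ratio}
With probability $1-o(1)$,
\[
 |\cL-1|^2\le\exp\Bigl(\sum_{\text{cycles }F\subseteq H}w(F)\Bigr)-1,
\]
where loops and pairs of parallel edges count as cycles.
\end{lemma}

\begin{proof}
Removing the special edges leaves rooted trees of depth less than $k_0$. Give each vertex an address consisting of the number of its tree, in order of creation, and the list positions leading to it from that tree's root. The possible addresses form a fixed forest $\mathcal F$ with $N^{O(1)}$ vertices.

If query $t$ reveals a special edge, let $i_t$ be the pair of addresses of its ends. Let $\chi_t$ be its sign times the signs on the paths from both ends to the roots of their trees. Given the past and $i_t$, this is unbiased. For other queries, use a dummy index and the sign of the revealed edge.

Given $j$ pairs of addresses, there is at most one edge set $E$ in $\mathcal F$ whose vertices of odd degree are exactly the addresses listed an odd number of times. Define $c_j=\rho^{j+|E|}$ if it exists. Define $c_j=0$ if it does not, or if a dummy index occurs. Then $Z_Q(c_j)$ is the contribution to $\cL$ of the even sets $F$ with $s(F)=j$, and $V_Q(c_j)$ is the sum of $\rho^{2|F|}$ over those sets.

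Apply Lemma~\ref{lem:moments} with $N\le M\le N^{O(1)}$. By Markov's inequality, except with probability $\sum_{j\ge1}e^{-pj}=o(1)$, we have $|Z_Q(c_j)|\le(eCp)^j\sqrt{V_Q(c_j)}$ for every $j\ge1$. Cauchy--Schwarz now gives
\[
 |\cL-1|^2\le\sum_{j\ge1}2^jZ_Q(c_j)^2\le\sum_{\emptyset\ne F\text{ even}}w(F).
\]
Every even set is an edge-disjoint union of cycles, and $w$ is multiplicative over such unions. This proves the claim.
\end{proof}

\subsection{Counting paths and cycles in the explored graph}

Since $1/2<\gamma<\kappa(\alpha)$, we can fix $\nu$ with $2-1/\gamma<\nu<\min\{1,2\alpha\}$. Put $\zeta=1-\gamma(2-\nu)>0$. For every $k\ge0$,
\begin{equation}\label{eq:growth}
 \frac QN\min\{r^k,Q\}\le\frac{Q^{2-\nu}}Nr^{\nu k}\le N^{-\zeta}r^{\nu k}.
\end{equation}
Paths below have no repeated vertices and may have length zero. A path with $j$ closing edges consists of those edges and $j+1$ forest segments. Each segment first goes up toward a root, and then goes down. Either portion may be empty.

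\begin{lemma}[Closing edges are sparse]\label{lem:sparse}
For a sufficiently large constant $C$, the following hold with probability $1-o(1)$.
\begin{enumerate}[label=(\roman*)]
\item For every vertex $v$ and $k\ge0$, the descendants exactly $k$ levels below $v$ carry at most $Cr^{\nu k}\log N$ ends of closing edges.
\item Every path of length $\ell$ has at most $C(1+\ell/\log N)$ closing edges.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix $v\in[N]$ and $k\le Q$. There are at most $m=2\min\{r^k,Q\}$ such descendants. Each query lands on one already seen with conditional probability at most $dm/N$. At most $dm$ queries are made from them, and each is closing with conditional probability at most $2dQ/N$.

Let $I_t$ indicate that query $t$ reveals a closing edge at one of these descendants, and let $p_t$ be its conditional mean. By Eq.~\eqref{eq:growth}, $\sum_tp_t=O(r^{\nu k})$ on every execution. Since $\E\exp(\sum_tI_t-(e-1)\sum_tp_t)\le1$, we have $\sum_tI_t\le O(r^{\nu k})+3\log N$ except with probability $N^{-3}$. A union bound proves (i).

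For (ii), describe a path by the ranks, in order of discovery, of the highest vertices of its $j+1$ segments, together with the type of each step (up, down, or closing). Also record the list position of each forest edge at its parent and both positions of each closing edge. There are at most $(2Q)^{j+1}(3d^2)^\ell$ descriptions.

A description names $j$ pairs of half-edges, each half-edge by a rank and a sequence of list positions. Once a name refers to a half-edge at a seen vertex, its meaning never changes. A named pair can become a closing edge only at a query where both names are defined, both half-edges are unmatched, and one of them is queried. There is at most one such query for each pair, and it succeeds with conditional probability at most $1/N$. To become $j$ distinct closing edges, the pairs must succeed at $j$ distinct queries. This has probability at most $N^{-j}$.

The expected number of paths with parameters $\ell,j$ is thus at most $2Q(2Q/N)^j(3d^2)^\ell$. Since $\gamma<1$, the sum over $\ell\le Q$ and $j>C(1+\ell/\log N)$ is $o(1)$ for large $C$.
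\end{proof}

\begin{lemma}\label{lem:cycles}
With probability $1-o(1)$, the cycles of $H$ have total weight at most $N^{-\zeta/4}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the total weight of the oriented paths in $H$. We first bound $\Sigma$ on the event in Lemma~\ref{lem:sparse}. At the cost of a factor two, we count only paths of length $\ell$ with at most $\ell/2$ downward steps.

Fix $\ell$, the number $j$ of closing edges, and the upward and downward length of each segment. Let the downward lengths be $k_1,\dots,k_{j+1}$. There are at most $2Q$ starting vertices, and upward steps are forced. For $i\le j$, the end of segment $i$ and the following closing edge can be chosen in at most $Cr^{\nu k_i}\log N$ ways. The last segment has at most $2\min\{r^{k_{j+1}},Q\}$ possible ends. By Eq.~\eqref{eq:growth}, the number of these paths is at most
\[
 4N^{1-\zeta}(C\log N)^jr^{\nu\ell/2}.
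\]

Fix $x$ with $r^{\nu/2-\alpha}<x<1$. There are at most $x^{-\ell}(1-x)^{-2j-2}$ choices of the $2j+2$ lengths. Moreover, $j=O(1+\ell/\log N)$, and the path has at most $3j+2+\ell/k_0$ special edges. Since $\rho^2=r^{-\alpha}$,
\begin{equation}\label{eq:paths}
 \Sigma\le N^{1-\zeta}\sum_{\ell\ge0}\bigl(r^{\nu/2-\alpha}/x\bigr)^\ell(\log N)^{O(1+\ell/\log N)}
 \le N^{1-\zeta}(\log N)^{O(1)}.
\end{equation}

Now return to the unconditioned process. Let $\mu_t$ be the expected weight of the cycles created by query $t$, given the earlier transcript. Each such cycle consists of the new edge and an existing path from the queried vertex. The query reaches the other end of a given path with probability at most $d/N$. Each vertex is queried at most $d$ times, and the weight of an existing path never changes. Hence $\sum_t\mu_t\le d^2\omega\Sigma/N$. By Eq.~\eqref{eq:paths}, this is at most $N^{-\zeta/2}$ with probability $1-o(1)$.

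Stop the process just before the sum of the $\mu_t$ would exceed $N^{-\zeta/2}$. The cycles created up to then have expected weight at most $N^{-\zeta/2}$. Markov's inequality completes the proof.
\end{proof}

Lemmas~\ref{lem:ratio} and~\ref{lem:cycles} give $\cL\to1$ in probability, which proves Proposition~\ref{prop:parity}.

\subsection{Expansion and farness of the lifts}

With probability $1-o(1)$, the nontrivial adjacency eigenvalues of $G_0$ have absolute value at most $2\sqrt r+o(1)$~\cite{Fri08}. Also, for a constant $b>0$, every ball of radius $b\log N$ contains at most one cycle~\cite{Bor20}. On a regular graph with the latter property, the adjacency matrix with uniform signs has norm at most $2\sqrt r+o(1)$ with probability $1-o(1)$~\cite{MOP20}. The spectrum of the lift is the union of the unsigned and signed spectra. Thus, as in~\cite{PS26,Mel26}, the uniform lift satisfies
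\begin{equation}\label{eq:yes}
 \lambda(G)\le\Lambda_d(1)+o(1),\qquad h(G)\ge d/2-\sqrt r-o(1)
\end{equation}
with probability $1-o(1)$. Here and below $D=d$. To analyze the planted lift, we relabel $(v,s)$ as $(v,s\sigma_v)$, so that its signs become $Z_e$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $0<\alpha'<\alpha$ with $\kappa(\alpha')>\kappa(\alpha)-\beta$. Put $\rho=r^{-\alpha'/2}$, $\mu=\rho r$, and $\theta'=\Lambda_d(\alpha')$, so that $d\theta'=\mu+r/\mu$. Fix $\xi>0$ with $\Lambda_d(\alpha)<\theta'-2\xi$ and $\theta'+2\xi<1$.

Let $f_k(v)$ be $\mu^{-k}$ times the sum, over non-backtracking walks of length $k$ from $v$, of the product of their signs $Z_e$. For $k\ge2$, the signed adjacency matrix $A_Z$ satisfies
\[
 A_Zf_k-d\theta'f_k=\mu(f_{k+1}-f_k)-(r/\mu)(f_k-f_{k-1}).
\]
If the ball of radius $k+1$ around $v$ is a tree, then
\[
 \E f_k(v)=d/r,\qquad
 \E(f_{k+1}(v)-f_k(v))^2=dr^k(1-\rho^2)\mu^{-2k-2}=O(r^{-(1-\alpha')k}).
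\]
Fix a large $k$. With probability $1-o(1)$, all but $o(N)$ of these balls are trees. Averages over $v$ of bounded functions of the signs in these balls concentrate, by Chebyshev's inequality. Hence, with probability $1-o(1)$, the function $f(v,s)=sf_k(v)$ on the lift satisfies
\[
 \|f\|^2\ge n,\qquad\|f\|_\infty=O(1),\qquad\|P_Gf-\theta'f\|\le\xi\|f\|.
\]

If $G'$ differs from $G$ in fewer than $\eps dn$ entries, then $\|(P_{G'}-P_G)f\|=O(\sqrt{\eps n})$. This is at most $\xi\|f\|$ for a small constant $\eps$. So $P_{G'}$ has an eigenvalue within $2\xi$ of $\theta'$. A graph in $\cU_{\Lambda_d(\alpha)}$ has no eigenvalue strictly between $\Lambda_d(\alpha)$ and $1$. The planted lift is therefore $\eps$-far from this class with probability $1-o(1)$.

By Eq.~\eqref{eq:yes}, a tester would distinguish the two distributions with advantage $1/3-o(1)$. Proposition~\ref{prop:parity}, applied with $\alpha'$, excludes this for $n^{\kappa(\alpha)-\beta}$ queries.
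\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Take $\rho=r^{-1/4}$, so that Proposition~\ref{prop:parity} applies for every $\gamma<1$. By Eq.~\eqref{eq:yes}, it remains to show that the planted lift is far from $\Xi_{c'}$. We adapt the farness argument of~\cite{Mel26}.

Put $c_0=d(1-\rho)/2<c'$. With probability $1-o(1)$, the layer $[N]\times\{1\}$ has $(c_0+o(1))N$ boundary edges, and $h(G_0)\ge1$. Fix $0<\xi\le1/4$ with $c'(1-2\xi)>c_0$. Suppose some $G'\in\Xi_{c'}$ differs from $G$ in at most $M=2\eps dn$ edges, where $\eps$ is a sufficiently small constant.

A component of $G'$ with at least $(1-\xi)n$ vertices would contain at least $(1-2\xi)N$ vertices from each layer. It would need more edges between the layers than $G'$ has. Therefore some union of components $S$ satisfies $\xi n\le|S|\le n/2$. Its boundary in $G$ has at most $M$ edges.

Let $V_i$ consist of the base vertices with exactly $i$ of their two copies in $S$. A base edge between different $V_i$ gives a boundary edge of $S$. Since $|V_2|\le N/2$ and $N-|V_0|\ge\xi N>M$, expansion of $G_0$ gives $|V_0|,|V_2|\le M$. Record the copy in $S$ of each $v\in V_1$ by a sign $\tau_v$, and choose the other $\tau_v$ arbitrarily. Then $Z_{vw}=\tau_v\tau_w$ on all but $(2d+1)M$ base edges. The probability that such a $\tau$ exists is at most
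\[
 2^N\left(\frac{1+\rho}2\right)^{dN/2}\sum_{i\le(2d+1)M}\binom{dN/2}i.
\]
For $d\ge13$ we have $((1+\rho)/2)^{d/2}<1/4$. The probability is therefore $o(1)$ for small $\eps$.
\end{proof}

\section{Limitations and open questions}

Equation~\eqref{eq:exact} gives the exponent at the Ramanujan bound for each degree, and the worst-case exponent for each $\alpha$. It does not give the exponent for every individual triple $(d,\lambda,\theta)$. In particular, we do not know the best approximation of a small spectral gap that is possible with $n^{1-\Omega(1)}$ queries. Our bounds also leave $n^{o(1)}$ factors undetermined. For $\alpha>1/2$, it is natural to ask whether the lower bound can be raised to $\Omega(n)$.

For edge expansion, Theorem~\ref{thm:edge} shows only that the ratio of the two thresholds must be bounded away from one. The upper bound still loses quadratically through Cheeger's inequality. We do not settle whether that loss is necessary for sublinear query complexity.

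\end{document}
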